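\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\qed{\hfill $\square$}
\newcommand{\RR}{\mathbb R}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\app}{\mathrm{app}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\begin{center}
{\LARGE The Cox--Voinov law for a moving\\[1ex] meniscus in Stokes flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\begin{abstract}
We study the steady displacement of one viscous fluid by another in a
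plane channel, for the Stokes equations with surface tension and Navier
slip. Solutions are constructed for small capillary number $\eps$,
uniformly in the slip length $\lambda$, in the regime where
$\eps\ln(1/\lambda)$ is of order one. We prove the logarithmic relation
between the apparent and microscopic contact angles predicted by Voinov
and Cox, including its constant term, for any viscosity ratio and
without the lubrication approximation. The main tool is a
one-dimensional invariant manifold for the no-slip problem, the
logarithm of the distance to the wall serving as time.
\end{abstract}

\section{Introduction}\label{int}

When the interface between two viscous fluids moves along a solid, the
contact angle seen by an observer depends on the speed. The simplest
setting for this effect is a meniscus travelling steadily through the
channel $\RR\times(0,2)$, the whole configuration being symmetric about
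the line $y=1$. In the moving frame, the meniscus is a curve
$\Gamma=\{x=h(y)\}$ with $h(0)=0$. We write $h'=\cot\theta$ with
$\theta(y)\in(0,\pi)$, and set $\bt=(\cos\theta,\sin\theta)$,
$\bn=(-\sin\theta,\cos\theta)$. The viscosity $\mu$ equals $1$ to the
right of $\Gamma$ and $M\ge0$ to the left, and $[\,\cdot\,]$ denotes the
right value minus the left value. The velocity $u$ and the stress
$T=\mu(\nabla u+\nabla u^\top)-p\,\mathrm{Id}$ satisfy
\begin{align}
&\operatorname{div}T=0\,,\quad \operatorname{div}u=0
 &&\text{in each fluid,}\label{s1}\\
&u_2=0\,,\quad u_1-1=\lambda\,\partial_yu_1
 &&\text{on } y=0\,,\label{s2}\\
&[u]=0\,,\quad u\cdot\bn=0\,,\quad \bt\cdot[T]\bn=0
 &&\text{on }\Gamma\,,\label{s3}
\end{align}
and the shape of $\Gamma$ is determined by
\begin{equation}\label{s4}
-\frac{d}{dy}\cos\theta=\eps\,\Sigma\,,\qquad \theta(0^+)=\theta_0\,,
\qquad\text{where }\ \Sigma(y):=\bn\cdot[T]\bn\,.
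\end{equation}
Here $\lambda$ is the slip length, $\theta_0$ is the microscopic contact
angle, and $\eps\ne0$ is the capillary number, which is positive when
the fluid on the right advances. If $M=0$, the left fluid is absent: all
fields are defined only to the right of $\Gamma$, and the condition
$[u]=0$ is dropped.

For $\lambda=0$ the dissipation in a wedge is infinite, as Huh and
Scriven observed \cite{HS71}, so the physically relevant limit
$\lambda\to0$ is singular. By formal asymptotics, Voinov \cite{Vo76} for
one fluid and Cox \cite{Co86} for two fluids found that the apparent
angle obeys
\begin{equation}\label{cox}
g(\theta_\app)\approx g(\theta_0)+\eps\ln\frac1\lambda\,,\qquad
g(\theta)=\int_0^\theta\frac{\mathrm d\beta}{f(\beta)}\,,
\end{equation}
where, with $s=\sin\theta$, $c=\cos\theta$ and $\bar\theta=\pi-\theta$,
\begin{equation}\label{fdef}
f(\theta)=2s\;
\frac{\bar\theta^2-s^2+2M(\theta\bar\theta+s^2)+M^2(\theta^2-s^2)}
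{(\theta-sc)(\bar\theta^2-s^2)+M(\bar\theta+sc)(\theta^2-s^2)}\;>\,0\,.
\end{equation}
Cox also derived the next term, which consists of one constant from the
slip region and one from the outer geometry; see also
\cite{HR82,KD79}. Formula (\ref{cox}) is the basic law of the
hydrodynamic theory of wetting, and we refer to \cite{BE09,SA13} for its
uses and experimental tests.

Two lines of rigorous work are related to it. For the Stokes and
Navier--Stokes equations, steady flows with moving contact points are
constructed in \cite{PS82,So93,So95}, and the stability of equilibria is
proved in \cite{GT18}. These results concern a fixed slip length, or the
contact angle $\pi$, and interfaces close to the static one. They do not
reach the regime $|\eps|\ln(1/\lambda)\sim1$, in which viscous forces
turn the interface through a finite angle. That regime has been analyzed
for the thin-film equation, which assumes one fluid and small slopes.
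Logarithmically corrected spreading laws are obtained in
\cite{DM21,GO02}. The results closest to ours are those of Giacomelli,
Gnann and Otto \cite{GGO16} and of Gnann and Wisse \cite{GW22}, who prove
the small-angle form of (\ref{cox}) for travelling waves, where the
problem is an ordinary differential equation. To our knowledge,
(\ref{cox}) has not been proved for the free boundary problem for which
it was proposed. We do so here for (\ref{s1})--(\ref{s4}).

To define the apparent angle, note that $\cos\theta$ is an affine
function of $y$ along a circle. The circle osculating $\Gamma$ at height
$y$ therefore meets the wall at the angle $\Theta(y)$ given by
\begin{equation}\label{adef}
\cos\Theta(y)=a(\tau):=\cos\theta(y)-y\,\frac{d}{dy}\cos\theta(y)\,,
\qquad \tau=\ln y\le0\,.
\end{equation}
We set $\theta_\app=\Theta(1)$. Fix $\delta\in(0,\pi/4)$ and $K\ge1$. A
\emph{regular meniscus} is a symmetric solution of
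(\ref{s1})--(\ref{s4}), classical away from the contact points, such
that $\sup_j\int_{j<x<j+1}|\nabla u|^2<\infty$, $|a|\le\cos\delta$, and
$a'$ has norm at most $K$ in $C^{1,1/2}$ on every interval of length
one. Solutions whose pressures differ by a common constant are
identified.

Two linear problems enter the constant term. Given $\theta\in(0,\pi)$,
let $\Sigma_\inn$ be the normal stress jump of the flow
(\ref{s1})--(\ref{s3}) in the half-plane $y>0$, when $\lambda=1$ and
$\Gamma$ is the ray of angle $\theta$. Let $\Sigma_\out$ be the same
quantity in the channel, when $\lambda=0$ and $\Gamma$ is the circular
arc with contact angle $\theta$. Both flows are defined in
Section~\ref{flow}, where the following integrals are seen to converge:
\begin{align*}
Q_\inn(\theta)&=\ln\sin\theta-\int_0^\infty\Bigl(
\frac{y^2\,\Sigma_\inn'(y)}{f(\theta)\sin\theta}+\mathbf 1_{y>1}\Bigr)
\frac{\mathrm dy}{y}\,,\\
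Q_\out(\theta)&=\ln\sin\theta+\int_0^1\Bigl(
\frac{y^2\,\Sigma_\out'(y)}{f(\theta)\sin\theta}+1\Bigr)
\frac{\mathrm dy}{y}\,.
\end{align*}

\begin{theo}\label{th1}
There exist $\eps_0,\kappa,C>0$, depending only on $M,\delta,K$, such
that the following holds for $0<|\eps|\le\eps_0$ and $0<\lambda\le1$. If
\begin{equation}\label{range}
g(\theta_0)\ \text{ and }\ g(\theta_0)+\eps\ln(1/\lambda)\ \text{ belong to }\
[g(2\delta),g(\pi-2\delta)]\,,
\end{equation}
there is exactly one regular meniscus. Whether or not (\ref{range})
holds, every regular meniscus satisfies, for $0<y\le1$,
\begin{equation}\label{law1}
\Bigl|g(\Theta(y))-g(\theta_0)-\eps\ln\Bigl(1+\frac y\lambda\Bigr)\Bigr|
+\bigl|\cos\theta(y)-(1-y)\cos\Theta(y)\bigr|\le C|\eps|\,,
\end{equation}
and
\begin{multline}\label{law2}
\Bigl|g(\theta_\app)-g(\theta_0)-\eps\Bigl(\ln\frac1\lambda
+Q_\inn(\theta_0)-Q_\out(\theta_\app)\Bigr)\Bigr|\\
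\le C\bigl(\eps^2\ln^2|\eps|+|\eps|\lambda^\kappa\bigr)\,.
\end{multline}
\end{theo}

In particular, let $\lambda\to0$ with $\eps\ln(1/\lambda)\to\gamma$,
under assumption (\ref{range}). Integrating (\ref{law1}) in $y$, we see
that the meniscus converges uniformly to a circular arc, whose contact
angle is $g^{-1}(g(\theta_0)+\gamma)$.

\begin{rem}\label{re1}
By (\ref{law1}), a condition like (\ref{range}) is necessary: no regular
meniscus exists if $g(\theta_0)+\eps\ln(1/\lambda)$ lies farther than a
fixed multiple of $|\eps|$ from $[g(\delta),g(\pi-\delta)]$. We make no
claim about angles tending to $0$ or $\pi$, where films are expected to
be entrained, nor about flows with inertia or time dependence.
\end{rem}

The separation of the inner and outer contributions in (\ref{law2})
persists at all orders. This makes precise the idea of Kafka and Dussan
\cite{KD79} that the slip region acts on the meniscus through a single
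number.

\begin{theo}\label{th2}
For $0<|\eps|\le\eps_0$ there are functions $G^\inn_\eps$ and
$G^\out_\eps$ on $[\delta,\pi-\delta]$, independent of $\lambda$, such
that every regular meniscus with $0<\lambda\le1$ satisfies
\begin{equation}\label{law3}
\Bigl|G^\out_\eps(\theta_\app)-G^\inn_\eps(\theta_0)
-\eps\ln\frac1\lambda\Bigr|\le C|\eps|\lambda^\kappa\,.
\end{equation}
The function $G^\inn_\eps$ is defined by a problem in the half-plane,
and $G^\out_\eps$ by a problem without slip. Uniformly on
$[\delta,\pi-\delta]$,
\begin{equation}\label{Gexp}
G^\inn_\eps=g+\eps Q_\inn+O(\eps^2\ln^2|\eps|)\,,\qquad
G^\out_\eps=g+\eps Q_\out+O(\eps^2\ln^2|\eps|)\,.
\end{equation}
\end{theo}

When $|\eps|\ln(1/\lambda)\sim1$, the error in (\ref{law3}) is
exponentially small in $1/|\eps|$.

Our method comes from the work of Gallay and Lauren\c cot \cite{GL07} on
the equation $\partial_tu-\Delta u+|\nabla u|^q=0$ with critical
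exponent, which builds on \cite{GW02,Wa97}. There, scale invariance
makes the equation autonomous in a logarithmic time, and a weighted
space isolates one neutral mode. After truncation, a one-dimensional
invariant manifold carries an ordinary differential equation, which
produces the logarithmic correction.

Since the capillary number is dimensionless, the no-slip problem in a
half-plane is also scale invariant, and hence autonomous in
$\tau=\ln y$. The neutral mode is the angle $\Theta$. Differentiating
(\ref{s4}) removes the unknown pressure constant and gives
\begin{equation}\label{red}
a'(\tau)=\eps\,\cF[a](\tau)\,,\qquad \cF[a](\tau)=y^2\,\Sigma'(y)\,.
\end{equation}
The functional $\cF$ depends on the whole interface, but the influence
of one scale on another decays exponentially in $\tau$. This plays the
part of the spectral gap. As (\ref{red}) is nonlocal in both directions,
we build the manifold as a set of entire solutions, in the spirit of
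\cite{Ch03,FS18}. To leading order the flow on it is
$d\Theta/d\tau=\eps f(\Theta)$. The next order also contributes to
(\ref{law2}), because it acts during a time of order $1/|\eps|$. We
compute it from the invariance of plane biharmonic problems under
inversion, which goes back to Michell \cite{Mi01}.

Section~\ref{flow} contains the estimates on $\cF$. The invariant
manifold is constructed in Section~\ref{man}, and Theorems~\ref{th1}
and~\ref{th2} are deduced in Section~\ref{ang}.

\section{Stokes flow with a prescribed interface}\label{flow}

As is customary for steady free boundary problems \cite{PS82,So95}, we
first solve (\ref{s1})--(\ref{s3}) for a given $\Gamma$. We allow any
slip length $\lambda\ge0$ and any half-width $H\in(0,\infty]$, with
symmetry about $y=H$ if $H<\infty$. From now on, constants depend only
on $M,\delta,K$.

Let $S=\RR\times(0,H)$ and $I=\{\tau\in\RR\,|\,\tau\le\ln H\}$. For
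$\tau\in I$, we denote by $|b|_{k,\tau}$ the norm of $b$ in
$C^{k,1/2}([\tau-1,\tau])$, and we set
$$
\|b\|_\tau=\sup_{\sigma\in I}e^{-\nu|\tau-\sigma|}\,|b|_{2,\sigma}\,,
\qquad \omega(\tau)=\min(1,e^\tau/\lambda)^\nu\,.
$$
The number $\nu\in(0,1/4]$ is chosen in Lemma~\ref{lin}, and $\omega=1$
if $\lambda=0$. Let $\cA_H$ be the convex set of functions $a$ on $I$
such that
$$
|a|\le\cos(\delta/2)\,,\qquad \sup_{\tau\in I}|a|_{2,\tau}\le K_1\,,
\qquad a'(\ln H)=0\ \text{ if }H<\infty\,,
$$
where $K_1=K_1(\delta,K)\ge2$ is fixed in Section~\ref{man}. Inverting
(\ref{adef}), we associate with $a\in\cA_H$ the interface defined by
\begin{equation}\label{ctoa}
\cos\theta(y)=y\int_y^H\frac{a(\ln t)}{t^2}\dd t\,,\qquad
h(y)=\int_0^y\cot\theta(t)\dd t\,.
\end{equation}
Then $|h'|\le\Lambda:=\cot(\delta/2)$. If $H<\infty$, we have
$h'(H)=h'''(H)=0$, so the even extension of $h$ across $y=H$ is of class
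$C^{4,1/2}$. The function $\eta_a(\tau)=e^{-\tau}h(e^\tau)$ is obtained
from $a$ by two one-sided convolutions with $e^{-|\tau|}$ and one
composition with a smooth function. Each convolution gains a derivative,
and $2\nu<1$. Hence $|\eta_a|_{4,\tau}\le C$ and
\begin{equation}\label{eta}
|\eta_a-\eta_b|_{4,\tau}\le C\|a-b\|_\tau\,,\qquad
|\eta_a+\eta_b-2\eta_{(a+b)/2}|_{4,\tau}\le C\|a-b\|_\tau^2\,.
\end{equation}

We write $u=(\psi_y,-\psi_x)$. The stream function $\psi$ vanishes on
$\partial S\cup\Gamma$, and the density of dissipation is
$\mu|E\psi|^2$, where $E\psi=(2\psi_{xy},\psi_{yy}-\psi_{xx})$. To
flatten $\Gamma$, let $L=4\Lambda+4$ and choose
$\chi\in C_c^\infty(-L,L)$ with $\chi=1$ on $[-1,1]$ and
$|\chi'|\le1/(2\Lambda)$. The map
$$
\Xi_a(x,y)=\bigl(x+\chi(x/y)h(y),\,y\bigr)
$$
is a diffeomorphism of $S$. It sends $\{x=0\}$ to $\Gamma$ and is the
identity outside the cone $|x|<Ly$. We put $\Psi=\psi\circ\Xi_a$.

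For $z=(x,y)$ and $r=|z|$, define
$$
\rho=\Bigl(\frac1r+\frac1H\Bigr)^{-1},\quad \xi=\ln r+\frac rH\,,\quad
\mathrm dm=\frac{\mathrm dz}{\rho^2}\,,\quad
J\Phi=\Bigl(\rho\nabla^2\Phi,\nabla\Phi,\frac\Phi\rho\Bigr)\,.
$$
Then $|\nabla\xi|=1/\rho$, $|\nabla^2\xi|\le C/\rho^2$, and the slices
$\{|\xi-\sigma|\le1\}$, $\sigma\in\RR$, have bounded $m$-measure. We
write $\langle F\rangle_\sigma$ for the $L^2(\mathrm dm)$ norm of $F$ on
such a slice. In the cone, $\rho$ is comparable to $y$ and
$|\xi-\ln y|\le C$.

Let $V$ be the space of functions
$\varphi\in H^2_{\rm loc}(\bar S\setminus\{0\})$ which vanish on
$\partial S\cup\{x=0\}$ and satisfy
$$
\|\varphi\|_V^2:=\int_S|J\varphi|^2\dd m
+\frac1\lambda\int_{y=0}\varphi_y^2\dd x<\infty\,.
$$
If $\lambda=0$, we require $\varphi_y=0$ on $y=0$ and omit all integrals
over the wall. If $M=0$, only the part $x>0$ is kept. The elements of
$V$ with compact support in $\bar S\setminus\{0\}$ are dense, and we
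call them test functions. The bilinear form of the problem is
\begin{align*}
B_a(\Phi,\varphi)&=\int_S\mu\,E(\Phi\circ\Xi_a^{-1})\cdot
E(\varphi\circ\Xi_a^{-1})\dd z
+\frac1\lambda\int_{y=0}\mu\,\Phi_y\varphi_y\dd x\\
&=\int_S\mathbb A_aJ\Phi\cdot J\varphi\dd m
+\frac1\lambda\int_{y=0}\mu\,\Phi_y\varphi_y\dd x\,.
\end{align*}
The matrix $\mathbb A_a(z)$ is bounded, and independent of $a$ outside
the cone. Inside the cone it is a smooth function of
$(\eta_a,\eta_a',\eta_a'')(\ln y)$, uniformly in $z$. Finally, let
$$
W_\tau=\exp\bigl(-3\nu\sqrt{1+(\xi-\tau)^2}\,\bigr)\,,\qquad
\cV=\{\Phi\,|\,W_\tau\Phi\in V\}\,.
$$
The space $\cV$ does not depend on $\tau$.

\begin{lem}\label{lin}
The following holds if $\nu$ is small enough. Let $a\in\cA_H$, and
assume that, for some $\tau\in\RR$ and $N\ge0$,
$$
\langle F\rangle_\sigma\le Ne^{2\nu|\sigma-\tau|}\ \ (\sigma\in\RR)\,,
\qquad \min(1,\lambda/\rho)^{1/2}|w|\le Ne^{2\nu|\xi-\tau|}\ \text{ on }y=0\,.
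$$
Then there is a unique $\Phi\in\cV$ such that
\begin{equation}\label{weak}
B_a(\Phi,\varphi)=\int_SF\cdot J\varphi\dd m
+\int_{y=0}w\,\varphi_y\,\frac{\mathrm dx}\rho
\end{equation}
for all test functions, and
$\langle J\Phi\rangle_\sigma\le CNe^{2\nu|\sigma-\tau|}$ for all
$\sigma\in\RR$.
\end{lem}

\noindent\textbf{Proof:} We first show that
$\|\varphi\|_V^2\le CB_a(\varphi,\varphi)$. Composition with $\Xi_a$
changes the norm by a bounded factor, so we may work in the original
coordinates. We treat the fluid on the right, the other one being
similar. Let $v=(\varphi_y,-\varphi_x)$.

Consider a square with one side on the wall. On that side $v_2=0$, and a
rigid motion with this property is constant. Korn's inequality thus
gives $\|\nabla v\|_{L^2}\le C\|E\varphi\|_{L^2}$ on the square. Next,
if a domain $\Omega$ is star-shaped with respect to a disc $D$, then
$$
\|\nabla v\|_{L^2(\Omega)}\le C\bigl(\|\nabla v+\nabla v^\top\|_{L^2(\Omega)}
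+\|\nabla v\|_{L^2(D)}\bigr)\,,
$$
where $C$ depends only on the ratio of the diameters \cite{KO88}. For
$R\le H$, this applies to $\Omega_R=\{h(y)<x<LR,\ 0<y<R\}$ and the disc
of radius $R/2$ centered at $((L-1)R,R/2)$. That disc is inscribed in a
square of $\Omega_R$ resting on the wall. We let $R\to\infty$ if
$H=\infty$. Otherwise we take $R=H$ and tile $\{x>LH\}$ by squares. In
both cases $\|\nabla^2\varphi\|_{L^2}\le C\|E\varphi\|_{L^2}$.

Now let $\gamma_R$ consist of the upper and right sides of $\Omega_R$.
We have $\varphi_x=0$ at one end of $\gamma_R$, and
$\varphi=h'\varphi_x+\varphi_y=0$ at the other. For almost every $R<H$
it follows that
\begin{equation}\label{hardy}
\int_{\gamma_R}\bigl(\rho^{-2}|\nabla\varphi|^2+\rho^{-4}\varphi^2\bigr)
\le C\int_{\gamma_R}|\nabla^2\varphi|^2\,.
\end{equation}
The same holds on the vertical sections of $\{x>LH\}$, where $\varphi$
and $\varphi_x$ vanish at the ends and $\varphi_y$ has zero mean.
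Integrating over these curves proves the coercivity.

Pointwise,
$J(W_\tau^{\pm1}\varphi)=W_\tau^{\pm1}(J\varphi+O(\nu)|J\varphi|)$.
Moreover $(W_\tau^{\pm1}\varphi)_y=W_\tau^{\pm1}\varphi_y$ on the wall.
The form $B_a(W_\tau^{-1}\,\cdot\,,W_\tau\,\cdot\,)$ therefore differs
from $B_a$ by $O(\nu)$, and we fix $\nu$ so that it is coercive on $V$.
On the wall $|\mathrm dx|/\rho=|\mathrm d\xi|$, and the trace inequality
gives
$$
\int_{y=0}\max(1,\rho/\lambda)\,\varphi_y^2\,\frac{\mathrm dx}\rho
\le C\|\varphi\|_V^2\,.
$$
Hence the right-hand side of (\ref{weak}), evaluated at $W_\tau\varphi$,
is at most $CN\|\varphi\|_V$. The Lax--Milgram theorem yields a unique
$\Phi\in\cV$, with
$\langle J\Phi\rangle_\tau\le C\|W_\tau\Phi\|_V\le CN$. To conclude, note
that the hypotheses also hold with $(\tau,N)$ replaced by
$(\sigma,Ne^{2\nu|\sigma-\tau|})$. \qed

\medskip
Fix a smooth function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on
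$[2,\infty)$, and set $\Psi_\star=y\,\zeta(2Ly/|x|)\,\zeta(4y/H)$. This
function vanishes in the cone and on $\partial S$. It satisfies
$\partial_y\Psi_\star=1$ on the wall, and $|J\Psi_\star|\le C$. By
definition, the \emph{flow associated with $a$} is the solution of
\begin{equation}\label{flowdef}
\Psi_a\in\Psi_\star+\cV\,,\qquad
B_a(\Psi_a,\varphi)=\frac1\lambda\int_{y=0}\mu\,\varphi_y\dd x
\quad\text{for all test functions.}
\end{equation}
This is the weak form of (\ref{s1})--(\ref{s3}). To solve it, we
subtract $(1-\zeta(r/\lambda))\Psi_\star$, or $\Psi_\star$ if
$\lambda=0$. We obtain (\ref{weak}) with
$|F|\le C\,\mathbf 1_{r\ge\lambda}$ and $|w|\le C\min(1,r/\lambda)$.
Since $r\le e^\xi$, both are bounded by $C\omega(\xi)$. By
Lemma~\ref{lin}, the flow exists, is unique, and satisfies
\begin{equation}\label{basic}
\langle J\Psi_a\rangle_\sigma\le C\omega(\sigma)\,,\qquad\sigma\in\RR\,.
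\end{equation}

If $\lambda>0$ and $H=1$, (\ref{basic}) implies that
$\sup_j\int_{j<x<j+1}|\nabla u|^2<\infty$. Conversely, by (\ref{hardy})
and the trace inequality, any symmetric solution of
(\ref{s1})--(\ref{s3}) with this property satisfies (\ref{flowdef}).

The pressure is determined up to one constant in each fluid. The
derivative
\begin{equation}\label{sigma}
\Sigma'(y)=\frac d{dy}\bigl[2\mu\,\bn\cdot(\nabla u)\bn\bigr]
-[\mu\Delta u]\cdot(h',1)
\end{equation}
does not involve these constants. We define
$\cF_{\lambda,H}[a](\tau)=y^2\Sigma'(y)$ for $y=e^\tau$, and drop the
indices when they are fixed. Uniqueness of the flow gives the scaling
relation
\begin{equation}\label{scal}
\cF_{\lambda,H}[a](\tau+\sigma)
=\cF_{\lambda e^{-\sigma},He^{-\sigma}}[a(\cdot+\sigma)](\tau)\,.
\end{equation}

\begin{prop}\label{prF}
Let $a,b\in\cA_H$ and $\tau\in I$. Then
\begin{align}
|\cF[a]|_{1,\tau}&\le C\omega(\tau)\,,\label{F1}\\
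|\cF[a]-\cF[b]|_{1,\tau}&\le C\omega(\tau)\|a-b\|_\tau\,,\label{F2}\\
|\cF[a]+\cF[b]-2\cF[\tfrac{a+b}2]|_{1,\tau}&\le C\|a-b\|_\tau^2\,,\label{F3}\\
|\cF_{\lambda,H}[a]-\cF_{0,H}[a]|_{1,\tau}&\le C(\lambda e^{-\tau})^\nu\,.
\label{F4}
\end{align}
If $H<\infty$, then $\cF[a](\ln H)=0$, and any extension
$\tilde a\in\cA_\infty$ of $a$ satisfies
\begin{equation}\label{F5}
|\cF_{\lambda,H}[a]-\cF_{\lambda,\infty}[\tilde a]|_{1,\tau}
\le C(e^\tau/H)^\nu\,.
\end{equation}
\end{prop}

\noindent\textbf{Proof:} We begin with local regularity. Let
$y_0\in[e^{\tau-1},e^\tau]$, and let $D$ be the disc with center $(0,1)$
and radius $1/2$. For a function $\Phi$, extended oddly across $y=H$,
set $\hat\Phi(z)=\Phi(y_0z)/y_0$ on $D$. Then
\begin{equation}\label{loc}
\|\hat\Phi\|_{H^2(D)}\le C\sup_{|\sigma-\tau|\le2}\langle J\Phi\rangle_\sigma\,.
\end{equation}
In $D$ the change of coordinates is the shear by
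$\hat h(y)=h(y_0y)/y_0$, which is bounded in $C^{4,1/2}$. The function
$\hat\Psi_a$ is a weak solution of $\cP_a\hat\Psi_a=0$, where $\cP_a$
stands for the following expressions in the sheared coordinates:
$$
\Delta^2\psi\ \text{ on each side},\quad
\psi|_\Gamma\ \text{ from each side},\quad [\partial_{\bn}\psi]\,,\quad
\bigl[\mu\bigl(\nabla^2\psi(\bn,\bn)-\nabla^2\psi(\bt,\bt)\bigr)\bigr]\,.
$$
The third one is omitted if $M=0$. Let $Y$ be the space of functions of
class $C^{4,1/2}$ up to $\{x=0\}$ on each side. Let $Z$ be the product
space in which the four expressions are measured in $C^{0,1/2}$,
$C^{4,1/2}$, $C^{3,1/2}$ and $C^{2,1/2}$, respectively. Then
$\cP_a:Y\to Z$ depends smoothly on $\hat h\in C^{4,1/2}$. So does the
third-order operator $\cN_a:Y\to C^{1,1/2}$ which gives $y^2\Sigma'$
through (\ref{sigma}).

After reflection of the left half-disc, $\cP_a$ is an elliptic boundary
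value problem. It satisfies the complementing condition. Indeed, for a
straight interface, consider a solution which oscillates along $\Gamma$
and decays away from it. Integration by parts over one period gives
$E\psi=0$, so $\psi$ is a polynomial, and therefore zero. Weak solutions
of our coercive problem are piecewise $H^4$, by the usual method of
tangential difference quotients. The regularity theory and Schauder
estimates of Agmon, Douglis and Nirenberg \cite{ADN64} then show that
$\hat\Psi_a\in Y$ locally, and that
\begin{equation}\label{adn}
\|\hat\Phi\|_{Y(D')}\le C\bigl(\|\cP_a\hat\Phi\|_{Z(D'')}
+\|\hat\Phi\|_{H^2(D'')}\bigr)
\end{equation}
for fixed concentric discs $D'\Subset D''\Subset D$. Away from $\Gamma$
the flow is smooth up to the wall. Estimate (\ref{F1}) follows from
(\ref{basic}), (\ref{loc}) and (\ref{adn}). Also $\Sigma'(H)=0$, since
$\Sigma$ is even about $y=H$.

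Next, $\Phi=\Psi_a-\Psi_b\in\cV$ solves (\ref{weak}) with
$F=(\mathbb A_b-\mathbb A_a)J\Psi_b$ and $w=0$. By (\ref{eta}) and
(\ref{basic}), Lemma~\ref{lin} applies with
$N=C\omega(\tau)\|a-b\|_\tau$. As
$\cP_a\hat\Phi=(\cP_b-\cP_a)\hat\Psi_b$, (\ref{adn}) gives
$\|\hat\Phi\|_{Y(D')}\le CN$. Writing
$\cN_a\hat\Psi_a-\cN_b\hat\Psi_b=\cN_a\hat\Phi+(\cN_a-\cN_b)\hat\Psi_b$,
we obtain (\ref{F2}).

For (\ref{F3}), let $d=(a+b)/2$ and $\Phi=\Psi_a+\Psi_b-2\Psi_d$. Any
family of linear maps $\mathcal L_a$ satisfies
\begin{multline*}
\mathcal L_a\Psi_a+\mathcal L_b\Psi_b-2\mathcal L_d\Psi_d
=\mathcal L_d\Phi+(\mathcal L_a+\mathcal L_b-2\mathcal L_d)\Psi_d\\
+(\mathcal L_a-\mathcal L_d)(\Psi_a-\Psi_d)
+(\mathcal L_b-\mathcal L_d)(\Psi_b-\Psi_d)\,.
\end{multline*}
We take $\mathcal L=B$, $\cP$ and $\cN$ in turn. By (\ref{eta}) and the
previous paragraph, the last three terms are of size
$C\|a-b\|_\tau^2\,e^{2\nu|\sigma-\tau|}$ at scale $e^\sigma$. For
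$\mathcal L=B$ and $\mathcal L=\cP$ the left-hand side vanishes, so
Lemma~\ref{lin} and (\ref{adn}) give
$\|\hat\Phi\|_{Y(D')}\le C\|a-b\|_\tau^2$. The choice $\mathcal L=\cN$
then proves (\ref{F3}).

For (\ref{F4}), let $\Psi^\lambda$ and $\Psi^0$ be the flows with and
without slip. Near a point of the wall, $\Psi^0-y$ is biharmonic with
zero Dirichlet data in a half-disc of radius comparable to $\rho$. Hence
$\rho|\partial_y^2\Psi^0|\le C$ on the wall, by (\ref{basic}).
Integration by parts shows that $\Psi^\lambda-\Psi^0$ solves
(\ref{weak}), for the slip length $\lambda$, with $F=0$ and
$w=\mu\rho\,\partial_y^2\Psi^0$. Since $1/\rho\le C(e^{-\xi}+1/H)$ and
$1/H\le e^{-\tau}$, we have
$$
\min(1,\lambda/\rho)^{1/2}\le(\lambda/\rho)^\nu
\le C(\lambda e^{-\tau})^\nu e^{\nu|\xi-\tau|}\,.
$$
Thus (\ref{F4}) follows from Lemma~\ref{lin} and (\ref{adn}).

In proving (\ref{F5}) we may assume that $e^\tau\le H/8$, in view of
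(\ref{F1}). We mark the two problems with superscripts $H$ and $\infty$.
By (\ref{ctoa}), the two functions $\cos\theta$ differ by a linear
function bounded by $y/H$. Hence
$|\eta^H-\eta^\infty|_{4,\sigma}\le Ce^\sigma/H$ for $\sigma\in I$. Let
$\zeta_H=\zeta(4r/H)$ and $\Phi=\zeta_H(\Psi^H-\Psi^\infty)$. On the
support of $\zeta_H$ the weights of the two problems are comparable, and
$$
B^\infty(\Psi^H-\Psi^\infty,\zeta_H\varphi)
=(B^\infty-B^H)(\Psi^H,\zeta_H\varphi)\,.
$$
Moving $\zeta_H$ to the first argument on the left produces terms
supported in $H/4\le r\le H/2$. So $\Phi$ solves (\ref{weak}) in the
half-plane, with $w=0$ and
$$
|F|\le C\,\frac rH\,\bigl(|J\Psi^H|+|J\Psi^\infty|\bigr)\,\mathbf 1_{r\le H/2}\,.
$$
Lemma~\ref{lin} applies with $N=C(e^\tau/H)^\nu$. Since $\zeta_H=1$ on
$y_0D$, we conclude as for (\ref{F2}). \qed

\medskip
For a straight interface without slip, we recover the computation of
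\cite{Co86,HS71}.

\begin{lem}\label{wedge}
If $a=\cos\theta$ is constant, then
$\cF_{0,\infty}[a]=-f(\theta)\sin\theta$.
\end{lem}

\noindent\textbf{Proof:} We use the notation of (\ref{fdef}), and set
$d=\theta^2-s^2$, $\bar d=\bar\theta^2-s^2$. In the sector
$0<\phi<\theta$, the function $\psi=rP(\phi)$ is biharmonic when
$P''+P=A\cos(\theta-\phi)-B\sin(\theta-\phi)$. For unit viscosity, the
shear and normal stresses on $\phi=\theta$ are then $A/r$ and $B/r$. We
impose $P(0)=P(\theta)=0$ and the radial velocities $P'(0)=U$,
$P'(\theta)=v$. Testing the equation against $\sin(\theta-\phi)$ and
$\cos(\theta-\phi)$, we find that it is solvable exactly when
$$
A=\frac2d\bigl(v(\theta-sc)+U(s-\theta c)\bigr)\,,\qquad
B=\frac{2s}d\,(vs+U\theta)\,.
$$
Take $U=1$ for the right fluid. The left fluid is the mirror image of
such a sector, with $(\theta,c,U)$ replaced by $(\bar\theta,-c,-1)$; let
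$\bar A,\bar B$ be its coefficients. Continuity of the shear stress
reads $A+M\bar A=0$. If $d_*$ is the denominator in (\ref{fdef}), this
gives $v\,d_*=M(s+\bar\theta c)d-(s-\theta c)\bar d$, whence
\begin{align*}
(vs+\theta)\,d_*&=d\,\bigl(\bar d+M(\theta\bar\theta+s^2+\pi sc)\bigr)\,,\\
(\bar\theta-vs)\,d_*&=\bar d\,\bigl(Md+\theta\bar\theta+s^2-\pi sc\bigr)\,.
\end{align*}
Therefore $\Sigma=(B-M\bar B)/r=f(\theta)\sin\theta/y$. As $J\psi$ is
bounded, this solution is the flow (\ref{flowdef}). \qed

\medskip
The functions $y^2\Sigma_\inn'$ and $y^2\Sigma_\out'$ of the
introduction are $\cF_{1,\infty}[\cos\theta]$ and
$\cF_{0,1}[\cos\theta]$. The integrals defining $Q_\inn$ and $Q_\out$
thus converge, by Lemma~\ref{wedge}, (\ref{F1}), (\ref{F4}) and
(\ref{F5}).

\begin{lem}\label{inv}
Let $\lambda=0$ and $H=\infty$. Suppose that the interfaces $\Gamma$ and
$\Gamma^*$ of two elements of $\cA_\infty$ are exchanged by the
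inversion $z\mapsto z/|z|^2$. Let $\partial_\ell$ be the derivative with
respect to arc length, oriented by increasing $y$. Then
$\partial_\ell\Sigma=\partial_\ell\Sigma^*$ at any point of $\Gamma$ on
the unit circle.
\end{lem}

\noindent\textbf{Proof:} In complex notation, let
$\psi^*(z)=|z|^2\psi(1/\bar z)$. Then
$$
\partial_{\bar z}^2\psi^*(z)=z\,\bar z^{-3}\,(\partial_z^2\psi)(1/\bar z)\,.
$$
Since $|E\psi|=4|\partial_{\bar z}^2\psi|=4|\partial_z^2\psi|$, and the
inversion multiplies areas by $|z|^{-4}$, the form
$\int\mu E\psi\cdot E\varphi$ is invariant. In terms of $\psi/r$, the
transformation is the reflection $\ln r\mapsto-\ln r$. It therefore
preserves the no-slip condition and the growth condition in
(\ref{flowdef}), and it maps the flow of $\Gamma$ to that of $\Gamma^*$.
For $\varphi\in C_c^\infty(S)$, not necessarily zero on $\Gamma$,
Green's formula gives
$$
\int_S\mu\,E\psi\cdot E\varphi\dd z
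=-\int_\Gamma\Sigma\,\partial_\ell\varphi\dd\ell
=\int_\Gamma\varphi\,\partial_\ell\Sigma\dd\ell\,.
$$
Hence $\int_\Gamma\varphi\,\partial_\ell\Sigma\dd\ell
=\int_{\Gamma^*}\varphi^*\partial_\ell\Sigma^*\dd\ell$. The claim follows
by concentrating $\varphi$ at a point of the unit circle, where the
conformal factor equals one. \qed

\section{Construction of the invariant manifold}\label{man}

Over long intervals of $\tau$ the angle may drift towards $0$ or $\pi$,
so we truncate (\ref{red}). Choose a smooth function
$\varpi:\RR\to[-\cos(\delta/2),\cos(\delta/2)]$, with bounded
derivatives, such that $\varpi(\alpha)=\alpha$ for
$|\alpha|\le\cos\delta$. Let $X_H$ be the set of functions $a$ on $I$
with $\sup_\tau|a'|_{1,\tau}\le K$, and with $a'(\ln H)=0$ if
$H<\infty$. We fix $K_1$ so that $\varpi\circ a\in\cA_H$ for all
$a\in X_H$, and consider
\begin{equation}\label{tr}
a'=\eps\,\cG_{\lambda,H}[a]\,,\qquad
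\cG_{\lambda,H}[a]:=\cF_{\lambda,H}[\varpi\circ a]\,.
\end{equation}
On $X_H$, the map $\cG$ inherits (\ref{scal}), (\ref{F1}), (\ref{F2}),
(\ref{F4}) and (\ref{F5}). In what follows $0<|\eps|\le\eps_0<1/2$, and
$\eps_0$ is decreased finitely many times.

\begin{lem}\label{fix}
Let $\alpha\in\RR$.
\begin{enumerate}
\item[{\bf (a)}] For $\tau_0\in I$, equation (\ref{tr}) has a unique
solution $a\in X_H$ with $a(\tau_0)=\alpha$. It is a Lipschitz function
of $\alpha$ for the norm $\|\cdot\|_{\tau_0}$. If $b\in X_H$ satisfies
$b(\tau_0)=\alpha$ and $b'=\eps(\cG[b]+R)$ with
$|R|_{1,\tau}\le Ne^{\nu|\tau-\tau_0|}$, then
$\|a-b\|_{\tau_0}\le C|\eps|N$.
\item[{\bf (b)}] If $\lambda>0$, equation (\ref{tr}) has a unique
solution $a\in X_H$ with $a(-\infty)=\alpha$. If $b\in X_H$ satisfies
$b(-\infty)=\alpha$ and $b'=\eps(\cG[b]+R)$ with
$|R|_{1,\tau}\le N(e^\tau/\lambda)^\nu$, then
$|a-b|_{2,\tau}\le C|\eps|N\max(1,e^\tau/\lambda)^\nu$.
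\end{enumerate}
\end{lem}

\noindent\textbf{Proof:} Elements of $X_H$ grow at most linearly, and
$X_H$ is complete for $\|\cdot\|_{\tau_0}$. By Proposition~\ref{prF},
the map
$$
(\mathcal Ta)(\tau)=\alpha+\eps\int_{\tau_0}^\tau\cG[a](\sigma)\dd\sigma
$$
sends $X_H$ into itself. By (\ref{F2}),
$|\cG[a]-\cG[b]|_{1,\sigma}\le Ce^{\nu|\sigma-\tau_0|}\|a-b\|_{\tau_0}$.
So $\mathcal T$ has Lipschitz constant $C|\eps|\le1/2$. Its fixed point
$a$ is Lipschitz in $\alpha$, and
$\|a-b\|_{\tau_0}\le2\|\mathcal Tb-b\|_{\tau_0}\le C|\eps|N$. This
proves (a).

For (b), take $\tau_0=-\infty$ and let
$\bar\omega(\tau)=\max(1,e^\tau/\lambda)^\nu$. We work with the elements
of $X_H$ that are bounded near $-\infty$, and with the norm
$\|b\|_*=\sup_\tau|b|_{2,\tau}/\bar\omega(\tau)$. Then
$\|b\|_\sigma\le\bar\omega(\sigma)\|b\|_*$, and
$$
\int_{-\infty}^\tau\omega(\sigma)\,\bar\omega(\sigma)\dd\sigma
=\frac1\nu\Bigl(\frac{e^\tau}\lambda\Bigr)^\nu\le\frac{\bar\omega(\tau)}\nu\,.
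$$
Hence $\mathcal T$ is again a contraction, and the same argument
applies. \qed

\medskip
Let $A_\alpha\in X_\infty$ be the solution of (\ref{tr}) with
$\lambda=0$, $H=\infty$ and $A_\alpha(0)=\alpha$. We define
$$
k_\eps(\alpha)=-\cG_{0,\infty}[A_\alpha](0)\,,\qquad
k(\alpha)=-\cG_{0,\infty}[\alpha]\,.
$$
By Lemma~\ref{wedge}, $k$ lies between two positive constants, and
$k(\cos\theta)=f(\theta)\sin\theta$ for $\theta\in[\delta,\pi-\delta]$.
By (\ref{F2}) and Lemma~\ref{fix}, $k_\eps$ is uniformly Lipschitz.
Since $\|A_\alpha-\alpha\|_0\le C|\eps|$, we also have
$|k_\eps-k|\le C|\eps|$. Consequently
$$
g_\eps(\alpha):=g(\pi/2)-\int_0^\alpha\frac{\mathrm d\beta}{k_\eps(\beta)}
$$
is a decreasing, uniformly bi-Lipschitz map of $\RR$ onto itself.

\begin{theo}\label{thman}
The Lipschitz curve
$\mathcal W=\{A_\alpha\,|\,\alpha\in\RR\}\subset X_\infty$ has the
following properties.
\begin{enumerate}
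\item[{\bf (a)}] It is invariant under translations in $\tau$, and its
elements solve $A'=-\eps\,k_\eps(A)$.
\item[{\bf (b)}] Let $a\in X_H$ solve (\ref{tr}), for any $\lambda$ and
$H$, and let $\mathcal E(\tau)=(\lambda e^{-\tau})^\nu+(e^\tau/H)^\nu$.
Then, for all $\tau\in I$,
\begin{equation}\label{attr}
\|a-A_{a(\tau)}(\cdot-\tau)\|_\tau
+\Bigl|\frac d{d\tau}\,g_\eps(a(\tau))-\eps\Bigr|
\le C|\eps|\,\mathcal E(\tau)\,.
\end{equation}
\end{enumerate}
\end{theo}

\noindent\textbf{Proof:} By (\ref{scal}), $\cG_{0,\infty}$ commutes with
translations. Uniqueness then gives
$A_\alpha(\cdot+\tau)=A_{A_\alpha(\tau)}$, and (a) follows by evaluating
(\ref{tr}) for this function at the origin.

In (b), if $H<\infty$, we extend $a$ evenly across $\ln H$. As
$a'(\ln H)=0$ and $|a'|_{1,\sigma}\le C|\eps|$, the extension belongs to
$X_\infty$. It satisfies $a'=\eps(\cG_{0,\infty}[a]+R)$ with
$|R|_{1,\sigma}\le C\mathcal E(\sigma)$ for all $\sigma\in\RR$. For
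$\sigma\in I$ this follows from (\ref{F4}) and (\ref{F5}). For
$\sigma>\ln H$ it holds because $R$ is bounded and $\mathcal E\ge1$.
Since $\mathcal E(\sigma)\le\mathcal E(\tau)e^{\nu|\sigma-\tau|}$,
Lemma~\ref{fix}(a) with $\tau_0=\tau$ bounds the first term in
(\ref{attr}). In particular, comparing the derivatives at $\tau$ and
using (a), we get
$|a'(\tau)+\eps k_\eps(a(\tau))|\le C|\eps|\mathcal E(\tau)$. Dividing by
$k_\eps(a(\tau))$ bounds the second term. \qed

\medskip
It remains to compute the flow on $\mathcal W$ to second order.

\begin{lem}\label{second}
Uniformly for $\theta\in[\delta,\pi-\delta]$,
$$
g_\eps(\cos\theta)=g(\theta)+\eps\ln\sin\theta+O(\eps^2)\,.
$$
\end{lem}

\noindent\textbf{Proof:} Let $\alpha=\cos\theta$ and
$\tau_*=\ln\sin\theta$. For small $q$, consider the curve $\Gamma_q$
whose polar angle is
$$
\beta(r)=\theta+\delta_1\tanh(q\ln r/\delta_1)\,,
$$
where $\delta_1>0$ is small and depends only on $\delta$. Its tangent
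angle is $\beta+\arctan(r\beta')$. It is a graph over the $y$-axis, and
the function $a_q$ given by (\ref{adef}) belongs to $\cA_\infty$. As the
cosine of the tangent angle is bounded, (\ref{ctoa}) recovers $\Gamma_q$
from $a_q$.

Along $\Gamma_q$ we have $\sigma:=\ln y-\tau_*=(1+O(q))\ln r$, so the
tangent angle equals $\theta+q(\sigma+1)+O(q^2(1+\sigma^2))$. This
expansion may be differentiated any fixed number of times. It follows
that
\begin{equation}\label{aq}
a_q(\tau_*+\sigma)=\alpha-q\,\sigma\sin\theta+O\bigl(q^2(1+\sigma^2)\bigr)\,,
\end{equation}
where the remainder is measured in $|\cdot|_{2,\sigma}$. Let
$F_\pm=\cF_{0,\infty}[a_{\pm q}](\tau_*)$. By (\ref{F3}), (\ref{F2}) and
(\ref{aq}),
$$
F_++F_-=-2k(\alpha)+O(q^2)\,.
$$
The inversion exchanges $\Gamma_q$ and $\Gamma_{-q}$. At their common
point $(\cos\theta,\sin\theta)$, the tangent angles are
$\theta\pm\arctan q$, and $\partial_\ell\Sigma$ equals $\Sigma'$ times
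the sine of that angle. Lemma~\ref{inv} thus gives
$(1+q\cot\theta)F_+=(1-q\cot\theta)F_-$, and so
$$
F_+=-k(\alpha)\,(1-q\cot\theta)+O(q^2)\,.
$$

We now choose $q=\eps f(\theta)$. Since
$\|A_\alpha-\alpha\|_\sigma\le C|\eps|(1+|\sigma|)$, (\ref{F2}) gives
$|A_\alpha'+\eps k(\alpha)|_{1,\sigma}\le C\eps^2(1+|\sigma|)$. As
$\varpi(\alpha)=\alpha$ and $\varpi'(\alpha)=1$, the function
$\varpi(A_\alpha(\sigma))$ also has the expansion (\ref{aq}). Using
(\ref{F2}) once more, we find $k_\eps(\alpha)=-F_++O(\eps^2)$. Therefore
$$
\frac d{d\theta}\,g_\eps(\cos\theta)=\frac{\sin\theta}{k_\eps(\cos\theta)}
=\frac1{f(\theta)}+\eps\cot\theta+O(\eps^2)\,,
$$
and we integrate from $\pi/2$. \qed

\section{The apparent contact angle}\label{ang}

We can now prove Theorems~\ref{th1} and~\ref{th2}. Let $H=1$ and
$0<\lambda\le1$.

For a regular meniscus, symmetry gives $\cos\theta(1)=0$ and $a'(0)=0$.
So $a\in X_1$, the interface is given by (\ref{ctoa}), and the flow is
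(\ref{flowdef}). By (\ref{red}), $a$ solves (\ref{tr}). The limit
$a(-\infty)$ exists by (\ref{F1}), and it equals $\cos\theta_0$ by
(\ref{ctoa}). Conversely, let $a\in X_1$ solve (\ref{tr}) with
$a(-\infty)=\cos\theta_0$ and $|a|\le\cos\delta$. Then
$(\cos\theta)'+\eps\Sigma$ is constant. It vanishes for exactly one
choice of the pressure difference between the fluids, and we obtain a
regular meniscus.

By Lemma~\ref{fix}(b), there is a unique solution $a\in X_1$ of
(\ref{tr}) with $a(-\infty)=\cos\theta_0$. Hence there is at most one
regular meniscus, and it exists if and only if $|a|\le\cos\delta$. Using
(\ref{F1}) for $\tau\le\ln\lambda$ and (\ref{attr}) for
$\tau>\ln\lambda$, we find
$$
\Bigl|\frac d{d\tau}\,g_\eps(a(\tau))-\eps\,\mathbf 1_{\tau>\ln\lambda}\Bigr|
\le C|\eps|\bigl(e^{-\nu|\tau-\ln\lambda|}+e^{\nu\tau}\bigr)\,,
\qquad\tau\le0\,.
$$
Integration yields
\begin{equation}\label{first}
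g_\eps(a(\tau))=g_\eps(\cos\theta_0)+\eps\ln(1+e^\tau/\lambda)+O(\eps)\,,
\qquad\tau\le0\,.
\end{equation}
Under (\ref{range}), the right-hand side stays within $O(\eps)$ of
$[g(2\delta),g(\pi-2\delta)]$. By Lemma~\ref{second}, it then lies
between $g_\eps(\cos\delta)$ and $g_\eps(-\cos\delta)$ if $\eps_0$ is
small. Since $g_\eps$ is monotone, $|a|\le\cos\delta$, which proves
existence.

For any regular meniscus, (\ref{first}) and Lemma~\ref{second} bound the
first term in (\ref{law1}). The second term is bounded because
$|a'|\le C|\eps|$ and
$$
\cos\theta(y)-(1-y)\,a(\tau)
=\int_\tau^0e^{\tau-\sigma}\bigl(a(\sigma)-a(\tau)\bigr)\dd\sigma\,.
$$

We turn to Theorem~\ref{th2}. Given $\theta\in[\delta,\pi-\delta]$, let
$a_\theta^\inn$ be the solution of (\ref{tr}) with parameters
$(1,\infty)$ and $a_\theta^\inn(-\infty)=\cos\theta$. Let
$a_\theta^\out$ be the solution with parameters $(0,1)$ and
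$a_\theta^\out(0)=\cos\theta$. By (\ref{attr}), there are numbers
$G_\eps^\inn(\theta)$ and $G_\eps^\out(\theta)$ such that
\begin{equation}\label{phase}
\begin{aligned}
g_\eps(a_\theta^\inn(\tau))&=G_\eps^\inn(\theta)+\eps\tau
+O(\eps e^{-\nu\tau})\,,&&\tau\ge0\,,\\
g_\eps(a_\theta^\out(\tau))&=G_\eps^\out(\theta)+\eps\tau
+O(\eps e^{\nu\tau})\,,&&\tau\le0\,.
\end{aligned}
\end{equation}
These are the asymptotic phases of the two solutions on $\mathcal W$.

Let $a$ correspond to a regular meniscus. By (\ref{F4}), it solves the
equation with parameters $(0,1)$ up to a remainder
$|R|_{1,\tau}\le C\lambda^\nu e^{\nu|\tau|}$. Lemma~\ref{fix}(a) with
$\tau_0=0$ gives
$$
|a(\tau)-a^\out_{\theta_\app}(\tau)|\le C|\eps|(\lambda e^{-\tau})^\nu\,,
\qquad\tau\le0\,.
$$
By (\ref{F5}), the even extension of $a$ solves the equation with
parameters $(\lambda,\infty)$ up to a remainder
$|R|_{1,\tau}\le Ce^{\nu\tau}$. Lemma~\ref{fix}(b) with $N=C\lambda^\nu$,
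together with (\ref{scal}), gives
$$
|a(\tau)-a^\inn_{\theta_0}(\tau-\ln\lambda)|\le C|\eps|e^{\nu\tau}\,,
\qquad\ln\lambda\le\tau\le0\,.
$$
We take $\tau=\frac12\ln\lambda$ in both estimates and apply $g_\eps$.
In view of (\ref{phase}),
$$
G_\eps^\out(\theta_\app)+\tfrac\eps2\ln\lambda
=G_\eps^\inn(\theta_0)-\tfrac\eps2\ln\lambda+O(\eps\lambda^{\nu/2})\,,
$$
which is (\ref{law3}) with $\kappa=\nu/2$.

To prove (\ref{Gexp}), let $\alpha=\cos\theta$ and write
$$
G_\eps^\inn(\theta)=g_\eps(\alpha)+\eps\int_\RR j_\eps(\tau)\dd\tau\,,\qquad
j_\eps=-\frac{\cG_{1,\infty}[a_\theta^\inn]}{k_\eps(a_\theta^\inn)}
-\mathbf 1_{\tau>0}\,.
$$
Let $j_0=-\cF_{1,\infty}[\alpha]/k(\alpha)-\mathbf 1_{\tau>0}$, so that
$\int_\RR j_0=Q_\inn(\theta)-\ln\sin\theta$. By (\ref{F1}), (\ref{F4})
and (\ref{attr}), both $j_\eps$ and $j_0$ are $O(e^{-\nu|\tau|})$.
Moreover, (\ref{F1}) gives
$\|a_\theta^\inn-\alpha\|_\tau\le C|\eps|(1+|\tau|)$, and so
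$|j_\eps-j_0|\le C|\eps|(1+|\tau|)$ by (\ref{F2}). Splitting the
integral at $|\tau|=\nu^{-1}\ln(1/|\eps|)$, we obtain
$$
\int_\RR|j_\eps-j_0|\dd\tau\le C|\eps|\ln^2|\eps|\,.
$$
With Lemma~\ref{second}, this is the first expansion in (\ref{Gexp}).
The second one follows in the same way, using (\ref{F5}) in place of
(\ref{F4}), from the identity
$$
G_\eps^\out(\theta)=g_\eps(\alpha)+\eps\int_{-\infty}^0\Bigl(
\frac{\cG_{0,1}[a_\theta^\out]}{k_\eps(a_\theta^\out)}+1\Bigr)\dd\tau\,.
$$
Theorem~\ref{th2} is proved. Inserting (\ref{Gexp}) into (\ref{law3})
gives (\ref{law2}) and completes the proof of Theorem~\ref{th1}. \qed

\end{document}
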